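\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Question}[Theorem]{Question}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bY}{\mathbf Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\Sym}{\mathsf{Sym}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Cotangent bundles of complete intersections]{On the ampleness and very ampleness\\ of cotangent bundles of complete intersections\\ with arbitrary polarizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle, in every characteristic, the three parts of Xie's conjectural strengthening of his Ampleness Theorem. On any smooth projective variety of dimension $N$, for arbitrary very ample line bundles $L_1,\dots,L_c$ with $c\ge N/2$, generic members of $|L_1^{d_1}|,\dots,|L_c^{d_c}|$ meet in a variety $X$ with ample cotangent bundle once all $d_i\ge 40N^2$. This proves the first two parts. The third part, which predicts that $\Sym^\kappa\Omega_X$ becomes very ample at a threshold independent of the degrees, is false. We determine the true growth of this threshold in $\PP^N$: it lies between $\rho/N$ and $\lceil 50N^3\rho\rceil$, where $\rho$ is an explicit ratio of two of the degrees.
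\end{abstract}

\maketitle

\section{\bf Introduction}

Debarre \cite{Deb} conjectured in 2005 that the intersection of at least $N/2$ generic hypersurfaces of large degrees in $\PP^N$ has ample cotangent bundle. This was proved by Xie \cite{Xie1} and by Brotbek and Darondeau \cite{BD}. Xie's theorem has a more general shape, for which we fix the following notation.

Let $\KK$ be an algebraically closed field of any characteristic, and let $\bP$ be a smooth projective $\KK$-variety of dimension $N$. Let $c,r\ge0$ be integers with:
\[
2c+r\ge N,\qquad n:=N-c-r\ge1,
\]
so that $n\le c$ and $n\le N/2$. Given very ample line bundles $A_1,\dots,A_{c+r}$ and hypersurfaces $H_i\in|A_i|$, put:
\[
V:=H_1\cap\dots\cap H_c,\qquad X:=H_1\cap\dots\cap H_{c+r}.
\]
For $\bP=\PP^N$ and generic hypersurfaces of degrees $d_i\ge N^{N^2}$, Xie showed that $\Omega_V|_X$ is ample \cite[Theorem 1.3]{Xie1}. In characteristic zero he also showed that $\Sym^\kappa\Omega_V|_X$ is very ample for $\kappa\ge16\,(\sum_{i\le c}d_i+\sum_{i\le c+r}d_i)^2$. He then asked for the following strengthening.

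\begin{Conjecture}[{\cite[Conjecture 1.5]{Xie1}}]\label{conj}
Let $L_1,\dots,L_{c+r}$ be very ample line bundles on $\bP$, and let $H_i\in|L_i^{d_i}|$ be generic.
\begin{itemize}
\item[\bf(i)] There is $\mathtt d_0(\bP,L_\bullet)$ such that $\Omega_V|_X$ is ample whenever all $d_i\ge\mathtt d_0$.
\item[\bf(ii)] One can choose $\mathtt d_0$ independently of the $L_i$.
\item[\bf(iii)] There is $\kappa_0(\bP)$, independent of the $d_i$, such that $\Sym^\kappa\Omega_V|_X$ is very ample for all $\kappa\ge\kappa_0$.
\end{itemize}
\end{Conjecture}

The theorem of Brotbek and Darondeau allows any $\bP$, with a single line bundle $L_1=\dots=L_c$. In that setting Deng \cite{Deng} obtained the bound $16c^2(2N)^{2N+2c}$. In $\PP^N_{\mathbb C}$, Brotbek \cite{Bro1,Bro2} and then Coskun and Riedl \cite{CR} found polynomial bounds in large codimension, the latter for $c\ge2n-2$. For several line bundles, the closest result is again due to Xie \cite{Xie2}: part (i) holds when the classes of the $L_i$ are proportional up to a relative error of about $N^{-N^2/2}$. To our knowledge, all three parts have remained open.

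We prove (i) and (ii) with a bound depending only on $N$. The line bundles $A_i$ need not even be powers.

\begin{Definition}
Let $d\ge1$ be an integer. A line bundle $A$ on $\bP$ \emph{has level $d$} if it is a tensor product of very ample line bundles $M_1,\dots,M_s$, $s\ge1$, such that every $A\otimes M_j^{-d}$ is nef.
\end{Definition}

For instance, $L^d$ has level $d$ if $L$ is very ample. So does $\cO(a,b)$ on a product of two projective spaces, for all $a,b\ge d$.

\begin{Theorem}[\bf Ampleness]\label{main}
Suppose that there is a set $I\subset\{1,\dots,c\}$ of $n$ indices such that $A_i$ has level $d_i$ for $i\in I$, with:
\begin{equation}\label{sigma}
\sigma:=\sum_{i\in I}\frac1{d_i}\le\frac1{80N}.
\end{equation}
Then $\Omega_V|_X$ is ample for generic $H_1,\dots,H_{c+r}$.
\end{Theorem}

\begin{Corollary}\label{cor}
{\bf(a)} Parts {\rm(i)} and {\rm(ii)} of Conjecture \ref{conj} hold with $\mathtt d_0=40N^2$.

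{\bf(b)} There is a line bundle $A_0$ on $\bP$ such that, whenever all $A_i\otimes A_0^{-1}$ are nef, $\Omega_V|_X$ is ample for generic $H_i\in|A_i|$.
\end{Corollary}

Here `generic' refers to a nonempty Zariski open set of equations, so these statements descend to any infinite field of definition. Up to the constant, \eqref{sigma} is the right condition for every multidegree in the critical codimension.

\begin{Proposition}\label{necessary}
Let $N=2n$. If a smooth complete intersection of multidegree $(d_1,\dots,d_n)$ in $\PP^N$ has nef cotangent bundle, then $\sum1/d_i\le8/N$. In particular, no bound $\mathtt d_0=o(N^2)$ is possible.
\end{Proposition}

We turn to part (iii). As in \cite{Xie1}, a vector bundle is \emph{very ample} if its sections generate its first-order jets at each point and its pairs of values at any two points. Call a pair $(I,S)$ of sets \emph{admissible} if:
\[
I\subset S\subset\{1,\dots,c+r\},\qquad I\subset\{1,\dots,c\},\qquad |I|+|S|=N,
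\]
which forces $n\le|I|\le N/2$. Define:
\[
\rho:=\min_{(I,S)\ \mathrm{admissible}}\ \frac{\max_{i\in S}d_i}{\min_{i\in I}d_i}\ \ge1.
\]
For $r=0$ and $d_1\ge\dots\ge d_c$, this reads $\rho=\min_{0\le j\le(c-n)/2}\,d_{j+1}/d_{n+2j}$.

\begin{Theorem}[\bf Very Ampleness]\label{very}
Let $H_i\in|L_i^{d_i}|$ be generic, with $L_i$ very ample, $d_1,\dots,d_c\ge40N^2$ and $d_{c+1},\dots,d_{c+r}\ge1$.
\begin{itemize}
\item[\bf(a)] There is a constant $\kappa_1(\bP,L_\bullet)$, independent of the degrees, such that $\Sym^\kappa\Omega_V|_X$ is very ample for all $\kappa\ge\kappa_1\rho$.
\item[\bf(b)] For $\bP=\PP^N$ and $L_i=\cO(1)$, one can take $\kappa_1=50N^3$.
\item[\bf(c)] For $\bP=\PP^N$ and $L_i=\cO(1)$, one has $H^0(X,\Sym^\kappa\Omega_V|_X)=0$ for $1\le\kappa<\rho/N$.
\end{itemize}
\end{Theorem}

Taking $d_i=R^i$ with $R$ large gives $\rho\ge R$ as soon as $n\ge2$. Hence:

\begin{Corollary}
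Part {\rm(iii)} of Conjecture \ref{conj} fails in $\PP^N$ for all $c,r$ as above with $n\ge2$. For equal degrees $d\ge40N^2$ in $\PP^N$, it holds with $\kappa_0=50N^3$.
\end{Corollary}

The proof of the Ampleness Theorem uses no special equations. It has three ingredients.
\begin{itemize}
\item[(1)] We construct a symmetric differential over a small auxiliary family of equations, with controlled degree in the parameters. This degree bounds its multiplicity along the curve under study (Section \ref{s:curves}).
\item[(2)] A Taylor expansion in the parameters removes this multiplicity, at a cost computed in Lemma \ref{kernel}.
\item[(3)] The Hodge index theorem selects, among the unrelated polarizations, one for which the Morse inequality applies (Section \ref{s:engine}).
\end{itemize}
Differentiation along a family is an idea of Ein--K\"uchle--Lazarsfeld \cite{EKL} and, for jet differentials, of Siu \cite{Siu} following Voisin \cite{Voi}. It was combined with Morse inequalities for Debarre's problem in \cite{Bro1,CR}, and Mourougane \cite{Mou} used these inequalities on total spaces of families. The proof of Theorem \ref{very} uses Frobenius arguments in the spirit of \cite{MR,Ara}, and the exact sequences of \cite{BR,Bro2}.

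We have not optimized the constants. Theorem \ref{very} gives the exact order of the threshold in the degrees, but not in $N$, and we leave open the following

\begin{Question}
For $c=N/2$, $r=0$ and large equal degrees in $\PP^N$, is the very ampleness threshold of order exactly $N^3$?
\end{Question}

\section{\bf Preliminaries and background geometry}

\subsection{Tangent directions}
Let $\pi\colon\bY\to\bP$ be the bundle of lines in $T_\bP$, and let $u$ be the class of the Serre line bundle, so that $\pi_*\cO(\kappa u)=\Sym^\kappa\Omega_\bP$. We often write line bundles additively, and we omit pullbacks.

A point $y=(x,[v])$ of $\bY$ is a subscheme of $\bP$ of length two supported at $x$. The sections of a line bundle $A$ on these subschemes form a rank two bundle $J(A)$ on $\bY$:
\[
0\to\cO(u+A)\to J(A)\to\cO(A)\to0.
\]
A section $F$ of $A$ induces a section of $J(A)$, which vanishes at $y$ exactly when $F(x)=dF|_x(v)=0$. If $M$ is very ample, then $H^0(M)$ generates $J(M)$, so $\det J(M)=u+2M$ is nef.

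Let $A=M_1\otimes\dots\otimes M_s$ have level $d$. We attach to this factorization:
\[
\ell:=A/d,\qquad W:=\bigotimes_jH^0(\bP,M_j),\qquad \mathcal R:=\ker\big(W\otimes\cO_\bY\twoheadrightarrow J(A)\big).
\]
All the classes $\ell-M_j$ are nef, hence $u+2\ell$ is nef. Since $u+t\ell$ is ample for $t\gg0$, it follows that $u+3\ell$ is ample.

\subsection{The cost of a derivative}
Let $\mu\ge0$. Call a vector bundle on a smooth projective curve \emph{$\mu$-bounded} if its dual has a filtration whose graded pieces are line bundles of degree $\le\mu$. This property passes to extensions and to quotient bundles. Hence it is also preserved by tensoring with a globally generated bundle. We write $a^+:=\max(a,0)$.

\begin{Lemma}\label{kernel}
For any morphism from a smooth projective curve $C$ to $\bY$, the pullback of $\mathcal R$ is $\mu$-bounded, with $\mu=(u\cdot C)^++2\,\ell\cdot C$.
\end{Lemma}

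\begin{proof}
Factor the evaluation map into two surjections:
\[
W\otimes\cO\to\bigotimes_jJ(M_j)\to J(A).
\]
It suffices to treat their kernels.

The first kernel is a quotient of a direct sum of copies of the bundles $\ker(H^0(M_j)\otimes\cO\to J(M_j))$. By contraction, each of these is a quotient of $\bigwedge^3H^0(M_j)\otimes\cO(-u-2M_j)$, which is $\mu$-bounded.

On fibres, the second map is $\KK[\epsilon_1,\dots,\epsilon_s]/(\epsilon_1^2,\dots,\epsilon_s^2)\to\KK[\epsilon]/(\epsilon^2)$, whose kernel is the ideal generated by the $\epsilon_j-\epsilon_k$. So the second kernel is a quotient of a direct sum of copies of the bundles $\ker(J(M_j)\otimes J(M_k)\to J(M_j+M_k))$. Each of these is an extension of $\cO(u+M_j+M_k)$ by $\cO(2u+M_j+M_k)$. As $u+2M_j$ and $u+2M_k$ are nef, both line bundles have degree at least $-(M_j+M_k)\cdot C\ge-\mu$.
\end{proof}

\subsection{Two classical inequalities}
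The first is Siu's form of the Morse inequality \cite[Theorem 2.2.15]{Laz}. For nef $\mathbb Q$-divisors $\alpha,\beta$ on an integral projective scheme of dimension $D$:
\begin{equation}\label{siu}
\alpha^D>D\,\alpha^{D-1}\beta\quad\Longrightarrow\quad\text{some positive multiple of $\alpha-\beta$ has a nonzero section}.
\end{equation}
It holds over any infinite field. Indeed, after perturbing and scaling, $\alpha$ and $\beta$ are very ample. For $E\in|\beta|$ one then has $h^0(q\alpha-q\beta)\ge h^0(q\alpha)-q\,h^0(E,q\alpha)$, which is positive for $q\gg0$.

The second is a case of the reverse Khovanskii--Teissier inequality (cf.\ \cite{LX}). On a projective $\KK$-variety of dimension $D\ge2$, let $(\cdot,\cdot)$ be the intersection pairing against a fixed product of $D-2$ nef classes. For nef $\beta,\gamma,\delta$:
\begin{equation}\label{hodge}
(\beta,\beta)(\gamma,\delta)\le2\,(\beta,\gamma)(\beta,\delta).
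\end{equation}
To see this, we may assume by continuity that all the classes are ample and rational, and compute on a resolution of a complete intersection surface. Write $\gamma=g\beta+\gamma'$ and $\delta=g'\beta+\delta'$ with $\gamma',\delta'$ orthogonal to $\beta$. The form is negative semidefinite on $\beta^\perp$, and $\gamma,\delta$ have nonnegative squares. So Cauchy--Schwarz gives $(\gamma',\delta')\le gg'(\beta,\beta)$, which is \eqref{hodge}.

\section{\bf A blueprint of the Ampleness Theorem}

\subsection{The Nefness Theorem}
In Sections 3--5, for $i=1,\dots,n$, the bundle $A_i$ has level $d_i$, with attached data $\ell_i,W_i,\mathcal R_i$. We assume that $\sigma=\sum_{i\le n}1/d_i\le1/(80N)$. For $F=(F_1,\dots,F_n)$ in $\mathbf W:=\bigoplus W_i$, let $\bY_F\subset\bY$ be the common zero locus of the induced sections of the $J(A_i)$.

\begin{Theorem}[\bf Nefness]\label{nef}
Assume that $\KK$ is uncountable. Let $Z_0\subset\bY$ be closed, with $\dim\pi(Z_0)\le2n$. For very generic $F\in\mathbf W$, every integral curve $C\subset Z_0\cap\bY_F$ satisfies:
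\[
u\cdot C\ \ge\ \frac1{96N\sigma}\,\min_i\,(\ell_i\cdot C).
\]
\end{Theorem}

We admit this until the next section.

\subsection{Proof of Theorem \ref{main}}
We may take $I=\{1,\dots,n\}$. Let $h$ be any ample $\mathbb Q$-divisor on $\bP$ such that all the $\ell_i-h$ are nef. We prove more precisely that, for generic hypersurfaces:
\begin{equation}\label{twist}
u-\frac{h}{100N\sigma}\quad\text{is ample on }\ \PP(T_V|_X).
\end{equation}
Adding a multiple of the nef class $h$ then shows that $u$ is ample.

Generic $V$ and $X$ are smooth of the expected dimensions, by Bertini's theorem. Ampleness is open in proper families \cite[Theorem 1.2.17]{Laz} and is insensitive to field extension. So we may assume that $\KK$ is uncountable. It suffices to find one system of equations $F_1,\dots,F_{c+r}$ such that the class \eqref{twist} is ample on the locus in $\bY$ where all the $F_i$ and $dF_1,\dots,dF_c$ vanish.

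Choose the last $c+r-n=N-2n$ hypersurfaces so that they meet in dimension $2n$, and let $Z_0$ be the preimage of their intersection. Take the first $n$ equations from a very generic $F\in\mathbf W$. Our locus then lies in $Z_0\cap\bY_F$, where $u-h/(96N\sigma)$ is nef by Theorem \ref{nef}. The class \eqref{twist} is a strict convex combination of this nef class and an ample class $u+th$ with $t\gg0$. \qed

\subsection{Proof of Corollary \ref{cor}}
Put $d=40N^2$. Since $n\le N/2$, levels $d_i\ge d$ satisfy \eqref{sigma}. This proves (a).

For (b), note that $\operatorname{Pic}(\bP)/d\operatorname{Pic}(\bP)$ is finite, because the N\'eron--Severi group is finitely generated and $\operatorname{Pic}^0(\bP)$ is divisible. Choose very ample representatives $M_j$ of its elements. By Fujita's vanishing theorem (recalled in Section \ref{s:very}) and Castelnuovo--Mumford regularity, there is a line bundle $M$ whose sum with any nef line bundle is very ample. We may assume that all the $M-M_j$ are nef. Put $A_0:=(d+1)M$.

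If $A-A_0$ is nef, write $A=M_j+dL$. Then $d(L-M)=(A-A_0)+(M-M_j)$ is nef, so $L$ is very ample. Moreover $A-dL$ and $A-dM_j$ are nef. Thus $A$ has level $d$, and Theorem \ref{main} applies. \qed

\section{\bf Controlling the curves}\label{s:curves}

\subsection{The Core Lemma}
Let $Z\subset\bY$ be a closed subvariety of dimension $\Delta\ge1$ with $\dim\pi(Z)\le2n$. Note that $\Delta\le2N-1$. Let $m_1,\dots,m_n$ be positive integers, and let $\lambda_1,\dots,\lambda_n$ be positive rational numbers, the least of which is $\lambda:=\lambda_1$. Let $\zeta_i$ be the hyperplane classes on $T:=\prod\PP^{m_i}$. On $Z\times T$ we consider the ample class:
\[
\alpha:=\xi+\sum_ik_i\zeta_i,\qquad\text{where}\quad \xi:=u+3\ell_1,\quad k_i:=\frac{m_i\lambda}{\Delta\lambda_i},
\]
and the $2n$ nef classes:
\[
B_i:=A_i+\zeta_i,\qquad B_{n+i}:=u+A_i+\zeta_i\qquad{\scriptstyle(i\,=\,1\,\cdots\,n)}.
\]
Their product $B:=B_1\cdots B_{2n}$ is the top Chern class of $\mathcal E:=\bigoplus_iJ(A_i)\otimes\cO(\zeta_i)$. For a polynomial $\Theta$ in divisor classes, put:
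\[
\langle\Theta\rangle:=\int_{Z\times T}\exp(\alpha)\,\Theta.
\]

\begin{Lemma}[\bf Core Lemma]\label{core}
If $\langle B\rangle>0$, then there is an index $e\in\{1,\dots,n\}$ with:
\[
\langle\ell_eB\rangle\le12N\sigma\,\frac{\lambda_e}\lambda\,\langle B\rangle.
\]
\end{Lemma}

Its proof is given in Section \ref{s:engine}.

\subsection{Proof of Theorem \ref{nef}}
If $C$ lies in a fibre of $\pi$, the assertion is clear. Otherwise all the numbers $\lambda_i:=\ell_i\cdot C$ are positive, and after renumbering the least one is $\lambda=\lambda_1$.

\smallskip\noindent{\sf Step 1. Moving the curve.}
The pairs $(F,C)$, with $C\subset Z_0\cap\bY_F$ an integral curve, form countably many irreducible flat families. As $F$ is very generic, our pair lies in a family which dominates $\mathbf W$. All its members have the same intersection numbers with divisors on $\bY$, and its total space is irreducible.

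The image of this total space in $\mathbf W\times Z_0$ contains a dense open subset $\mathcal Z$ of its closure. Thus $\dim\mathcal Z\ge\dim\mathbf W$, and for each $(F',y)\in\mathcal Z$ some member $C'\subset\bY_{F'}$ of the family passes through $y$. Let $Z$ be the closure of the projection of $\mathcal Z$ to $Z_0$, and let $\Delta:=\dim Z$. All members of the family lie in $Z$.

\smallskip\noindent{\sf Step 2. A small auxiliary family.}
For generic $y_0\in Z$, the fibre $\mathcal Z_{y_0}\subset\mathbf W$ has pure codimension:
\[
m:=\dim\mathbf W+\Delta-\dim\mathcal Z\le\Delta.
\]
Take a smooth point $F^0$ of the reduced fibre. Its tangent space has a complement in $\mathbf W$ with a basis of the form $G^0_{ij}\in W_i$, $1\le j\le m_i$, where $\sum m_i=m$. Since $\mathcal Z_{y_0}\subset\bigoplus\mathcal R_{i,y_0}$, every $m_i$ is at least $2$. We use these $Z,m_i,\lambda_i$ in the Core Lemma. Observe that:
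\begin{equation}\label{k}
\sum_ik_i\le1,\qquad\sum_ik_i\lambda_i\le\lambda.
\end{equation}

Let $\mathbf G:=\prod W_i^{m_i+1}$, with points $G=(G_{ij})_{0\le j\le m_i}$. Define:
\[
\Psi\colon\ \mathcal Z\times\prod_iW_i^{m_i}\times\mathbb A^m\to Z\times\mathbf G,\qquad
\big(F',y,(G_{ij})_{j\ge1},(t_{ij})_{j\ge1}\big)\mapsto(y,G),
\]
where $G_{i0}:=F'_i-\sum_{j\ge1}t_{ij}G_{ij}$. The source and the target are irreducible of the same dimension. By the choice of the $G^0_{ij}$, the point $(F^0,y_0,G^0,0)$ is isolated in its fibre. Hence $\Psi$ is dominant.

\smallskip\noindent{\sf Step 3. A symmetric differential.}
Write $[t_{i0}:\dots:t_{im_i}]$ for the coordinates of $\PP^{m_i}$, and set:
\[
\mathbf\Gamma:=\Big\{(y,t,G)\in Z\times T\times\mathbf G\ :\ \sum_{j=0}^{m_i}t_{ij}G_{ij}\in\mathcal R_{i,y}\ \text{ for all }i\Big\}.
\]
The vector space $\mathbf G$ generates $\mathcal E$, and $\mathbf\Gamma$ is the total space of the kernel of $\mathbf G\otimes\cO\to\mathcal E$. So $\mathbf\Gamma$ is integral. Its projection to $Z\times\mathbf G$ is dominant, because $\Psi$ is.

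Let $\Gamma$ be the generic fibre of $\mathbf\Gamma\to\mathbf G$. It is an integral projective scheme over $\KK(\mathbf G)$, and it is the zero scheme, of the expected dimension, of a section of $\mathcal E$. Hence $B$ is a positive multiple of $[\Gamma]$ by \cite[Proposition 14.1]{Ful}, and $\langle B\rangle>0$. The hypothesis of \eqref{siu} on $\Gamma$ reads $\langle\beta B\rangle<\langle B\rangle$.

Take $e$ from the Core Lemma, and any rational number $\tau$ with:
\begin{equation}\label{tau}
0<\tau\lambda_e<\frac\lambda{12N\sigma}.
\end{equation}
By \eqref{siu}, some sufficiently divisible multiple $q(\alpha-\tau\ell_e)$ has a nonzero section on $\Gamma$. After clearing denominators in $G$, we obtain:
\[
0\ne\omega\in H^0\Big(\mathbf\Gamma,\ q(\xi-\tau\ell_e)+\sum_iqk_i\zeta_i\Big).
\]

\smallskip\noindent{\sf Step 4. Bounding the multiplicity.}
The image of $\{\omega\ne0\}$ contains a dense open subset of $Z\times\mathbf G$. Since $\Psi$ is dominant, we can fix a point $(F^*,y,(G^*_{ij}),t^*)$ of its source whose image $(y,G^*)$ lies in that subset. The fibre of $\mathbf\Gamma$ over $(y,G^*)$ is a product $\prod\Lambda_i$ of linear subspaces $\Lambda_i\subset\PP^{m_i}$. It contains $t^*$, where we put $t^*_{i0}=1$. On this fibre, $\omega$ is a nonzero form of degree $qk_i$ in the $i$-th factor.

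On the chart of $\mathbf\Gamma$ where all $t_{i0}=1$, use $\sum_jt_{ij}G_{ij}$ as a coordinate in place of $G_{i0}$. This identifies the chart with the total space over $Z$ of the bundle $\bigoplus\mathcal U_i$, where:
\[
\mathcal U_i:=\mathcal R_i\oplus\big(W_i^{m_i}\oplus\KK^{m_i}\big)\otimes\cO.
\]
The affine part of $\Lambda_i$ becomes an affine subspace of $\mathcal U_{i,y}$, and $\omega$ becomes a fibrewise polynomial function with values in $\cO(q\xi-q\tau\ell_e)$.

Let $\widetilde C$ be the normalization of a member $C'\subset Z\cap\bY_{F^*}$ of our family passing through $y$. The constants $(F^*,(G^*_{ij}),t^*)$ define a section of $\bigoplus\mathcal U_i$ over the whole of $\widetilde C$. Translate this section to zero, and expand $\omega$ into multihomogeneous components:
\[
\omega_a\in H^0\Big(\widetilde C,\ \cO(q\xi-q\tau\ell_e)\otimes\bigotimes_i\Sym^{a_i}\mathcal U_i^\vee\Big)\qquad{\scriptstyle(a\,\in\,\mathbb N^n)}.
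\]
After the translation, the affine part of $\Lambda_i$ is a vector subspace of $\mathcal U_{i,y}$. On the product of these subspaces, $\omega$ is a nonzero polynomial of degree at most $qk_i$ in the $i$-th group of variables. Therefore $\omega_a\ne0$ for some $a$ with $a_i\le qk_i$ for all $i$.

\smallskip\noindent{\sf Step 5. Taking degrees.}
By Lemma \ref{kernel}, $\mathcal U_i$ is $\mu_i$-bounded on $\widetilde C$, with $\mu_i=(u\cdot C)^++2\lambda_i$. So $\bigotimes\Sym^{a_i}\mathcal U_i^\vee$ is filtered by line bundles of degree at most $\sum a_i\mu_i$. The existence of $\omega_a\ne0$ now forces:
\[
u\cdot C+3\lambda-\tau\lambda_e+\sum_ik_i\mu_i\ge0.
\]
Use \eqref{k}, and let $\tau$ tend to its upper limit in \eqref{tau}. Since $5\le1/(16N\sigma)$, we get:
\[
u\cdot C+(u\cdot C)^+\ \ge\ \frac\lambda{12N\sigma}-5\lambda\ \ge\ \frac\lambda{48N\sigma}.
\]
Hence $u\cdot C$ is positive, and it is at least $\lambda/(96N\sigma)$. \qed

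\section{\bf The numerical engine}\label{s:engine}

We keep the notation of the Core Lemma, and write $\widehat B_l:=\prod_{j\ne l}B_j$.

\subsection{Selecting a polarization}

\begin{Lemma}\label{select}
Assume that $\langle B\rangle>0$. For any positive numbers $w_1,\dots,w_{2n}$, there is an index $p$ such that:
\[
\langle B_p\widehat B_l\rangle\le2\,\frac{w_p}{w_l}\,\langle B\rangle\qquad{\scriptstyle(l\,=\,1\,\cdots\,2n)}.
\]
\end{Lemma}

\begin{proof}
Put $Q_{pl}:=w_l\langle B_p\widehat B_l\rangle/(w_p\langle B\rangle)$, so that $Q_{pp}=1$. For $l\ne l'$, apply \eqref{hodge} to the pairing $(\beta,\gamma)=\langle\beta\gamma\prod_{j\ne l,l'}B_j\rangle$:
\[
(B_l,B_l)(B_p,B_{l'})\le2\,(B_l,B_p)(B_l,B_{l'}).
\]
This says that $Q_{pl}Q_{ll'}\le2Q_{pl'}$. Hence the relation `$Q_{pl}>2$' is transitive, and it is irreflexive. As the index set is finite, some $p$ satisfies $Q_{pl}\le2$ for every $l$.
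\end{proof}

\subsection{Proof of Core Lemma \ref{core}}
If $\Theta=\Theta_Z\prod\zeta_i^{b_i}$, with $\Theta_Z$ a product of $b$ nef classes on $Z$, then:
\[
\langle\Theta\rangle=\frac{\xi^{\Delta-b}\cdot\Theta_Z}{(\Delta-b)!}\ \prod_i\frac{k_i^{m_i-b_i}}{(m_i-b_i)!},
\]
which is read as zero if an exponent is negative. Since $m_i/k_i=\Delta\lambda_i/\lambda$, every nonnegative combination $\Theta$ of such products satisfies:
\begin{equation}\label{drop}
\langle\xi\Theta\rangle\le\Delta\langle\Theta\rangle,\qquad\langle\zeta_i\Theta\rangle\le\frac{\Delta\lambda_i}\lambda\langle\Theta\rangle.
\end{equation}
For $i=1,\dots,n$, put:
\[
w_i=w_{n+i}:=d_i\lambda_i,\qquad x_i:=\frac{\Delta\lambda_i}\lambda,\qquad x_{n+i}:=2x_i,\qquad\text{so that}\quad\sum_{l=1}^{2n}\frac{x_l}{w_l}=\frac{3\Delta\sigma}\lambda.
\]
Take $p$ from Lemma \ref{select}, and let $e\le n$ be the index with $p\in\{e,n+e\}$.

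Set $A'_i=A'_{n+i}:=A_i$. As $\dim\pi(Z)\le2n$, the product $\ell_eA'_1\cdots A'_{2n}$ vanishes on $Z$. Telescoping therefore gives:
\[
\ell_eB=\sum_{l=1}^{2n}(B_l-A'_l)\ \ell_e\prod_{j<l}A'_j\prod_{j>l}B_j.
\]
Compare divisor classes by nefness of their difference. We have $B_i-A'_i=\zeta_i$ and $B_{n+i}-A'_{n+i}\le\xi+\zeta_i$. By \eqref{drop}, replacing the factor $B_l-A'_l$ by the number $x_l$ can only increase the bracket of the $l$-th term. Next, $A'_i\le B_i$ and $(1-2/d_i)A'_{n+i}\le B_{n+i}$, because $u+2\ell_i$ is nef. As $\prod(1-2/d_i)\ge1-2\sigma$, we obtain:
\[
(1-2\sigma)\,\langle\ell_eB\rangle\le\sum_lx_l\,\langle\ell_e\widehat B_l\rangle.
\]
Finally, $(1-2\sigma)d_e\ell_e\le(d_e-2)\ell_e\le B_p$. So Lemma \ref{select} yields:
\[
(1-2\sigma)^2\,\langle\ell_eB\rangle\le2\lambda_e\sum_l\frac{x_l}{w_l}\,\langle B\rangle=6\Delta\sigma\,\frac{\lambda_e}\lambda\,\langle B\rangle.
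\]
We conclude by noting that $(1-2\sigma)^2\ge1-4\sigma\ge1-\frac1{2N}\ge\frac\Delta{2N}$. \qed

\section{\bf Necessity of the degree condition}

We prove Proposition \ref{necessary}. Let $e_j$ be the elementary symmetric functions of $d_1,\dots,d_n$, with $e_{-1}=0$, and put $\sigma=\sum1/d_i$. Define integers $s_j$ by:
\[
\sum_js_jz^j=\frac{\prod_i(1+d_iz)}{(1+z)^{N+1}}.
\]
If $h$ is the hyperplane class, then $s_j\deg X=u^{n-1+j}h^{n-j}$ on $\PP(T_X)$ for $0\le j\le n$. So nefness gives $s_0,\dots,s_n\ge0$.

We have $e_{n-j}=\sum_{k=0}^ns_{n-k}\binom{N+1}{k-j}$. Thus the weights $s_{n-k}\binom{N+1}k/e_n$ form a probability distribution on $\{0,\dots,n\}$. Denote its expectation by $\mathbb E$, and put $\phi(k):=k/(N+2-k)$. Then:
\[
\mathbb E[\phi(k)]=\frac{e_{n-1}}{e_n}=\sigma,\qquad
\mathbb E[\phi(k)\phi(k-1)]=\frac{e_{n-2}}{e_n}\le\frac{\sigma^2}2.
\]
For $0\le k\le n$ we have $\phi(k)-\phi(k-1)=\frac{N+2}{(N+2-k)(N+3-k)}\le\frac4N$. Hence:
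\[
\frac{\sigma^2}2\ \ge\ \mathbb E[\phi(k)^2]-\frac{4\sigma}N\ \ge\ \sigma^2-\frac{4\sigma}N,
\]
that is, $\sigma\le8/N$. For equal degrees this means $d\ge N^2/16$. \qed

\section{\bf Very ampleness of $\Sym^\kappa\Omega_V|_X$}\label{s:very}

\subsection{A substitute for Kodaira vanishing}
We recall Fujita's theorem, which holds in all characteristics \cite[1.4.35--36]{Laz}. For a coherent sheaf $\mathcal F$ and an ample line bundle $\mathcal M$ on a projective variety, there is $q_0$ such that $\mathcal F\otimes\mathcal M^q\otimes\mathcal D$ has no higher cohomology for all $q\ge q_0$ and all nef line bundles $\mathcal D$.

Call a smooth subvariety $Y\subset\bY$ a \emph{nef intersection} if there is a chain $\bY=Y_0\supset\dots\supset Y_s=Y$ in which each $Y_l$ is an effective Cartier divisor in $Y_{l-1}$, and each $\mathcal B_l:=\cO_{Y_{l-1}}(Y_l)|_Y$ is nef.

\begin{Lemma}\label{kodaira}
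Let $\mathcal H$ be an ample line bundle on $\bY$. There is an integer $b\ge0$ such that, for every nef intersection $Y$ and every line bundle $\mathcal M$ on $Y$ with $\mathcal M-b\mathcal H$ ample:
\[
H^i(Y,K_Y+\mathcal M)=0\qquad{\scriptstyle(i\,\ge\,1)}.
\]
One can take $b=0$ if $\bP=\PP^N$.
\end{Lemma}

\begin{proof}
In characteristic zero this is Kodaira's theorem, with $b=0$. In characteristic $p$, the trace of Frobenius gives an exact sequence of vector bundles:
\begin{equation}\label{trace}
0\to\mathcal Q\to\mathrm{Fr}_*K_\bY\to K_\bY\to0.
\end{equation}
Regard $\mathcal G:=\mathcal M\otimes\bigotimes\mathcal B_l$ as a sheaf on $\bY$, so that $K_\bY\otimes\mathcal G=K_Y\otimes\mathcal M$. Tensoring \eqref{trace} with $\mathcal G$ gives an exact sequence:
\begin{equation}\label{long}
H^i(K_\bY\otimes\mathrm{Fr}^*\mathcal G)\to H^i(Y,K_Y+\mathcal M)\to H^{i+1}(\mathcal Q\otimes\mathcal G).
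\end{equation}
The sheaf $\mathrm{Fr}^*\mathcal G$ is a line bundle on the scheme defined by the $p$-th powers of the local equations of $Y$. Filter it by the powers of the ideal of $Y$, and then by monomials in these equations. The graded pieces of $K_\bY\otimes\mathrm{Fr}^*\mathcal G$ are the following line bundles on $Y$:
\[
K_Y+p\mathcal M+\sum_l(p-1-j_l)\mathcal B_l\qquad{\scriptstyle(0\,\le\,j_l\,\le\,p-1)}.
\]

Fix $i\ge1$ and $b\ge0$. Suppose that the first map of \eqref{long} is surjective whenever $\mathcal M-b\mathcal H$ is ample. If $H^i(K_Y+\mathcal M)\ne0$ for one such $\mathcal M$, then the same holds for some $\mathcal M'=p\mathcal M+\text{nef}$, and $\mathcal M'-b\mathcal H$ is again ample. Iterating contradicts Fujita's theorem. So this surjectivity implies the desired vanishing in degree $i$.

If $\bP=\PP^N$, then $\bY$ is a flag variety, hence is Frobenius split \cite{MR}. So \eqref{trace} splits, and $b=0$ works.

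In general, take a left resolution of $\mathcal Q$ whose $j$-th term is a sum of copies of $K_\bY\otimes\mathcal H^{-a_j}$, with $a_j\ge0$. It stays exact after tensoring with $\mathcal G$. Put $a:=\max_{j\le\dim\bY}a_j$. If $b'$ works in all degrees $>i$, then $H^{i+1}(\mathcal Q\otimes\mathcal G)=0$ whenever $\mathcal M-(b'+a)\mathcal H$ is ample. Hence $b'+a$ works in all degrees $\ge i$. Descending induction on $i$, starting at $\dim\bY$, finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{very} (a), (b)}
For a set $S$ of indices, write $X_S:=\bigcap_{i\in S}H_i$. For generic hypersurfaces, all the $X_S$ are smooth of the expected dimensions. Fix an admissible pair $(I,S)$ which attains $\rho$. Put $\delta:=\max_Sd_i$ and $\sigma:=\sum_I1/d_i$. As $|I|\le N/2$:
\[
\sigma\le\frac1{80N},\qquad\sigma\delta\le\frac{N\rho}2.
\]
Let $L:=L_1$, and choose a rational $\varepsilon>0$ with all the $L_i-\varepsilon L$ nef. Since $\dim X_S=|I|$, we may apply \eqref{twist} to $X_S\subset X_I$. Thus $u-\varepsilon L/(100N\sigma)$ is ample on:
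\[
Y:=\PP(T_{X_I}|_{X_S}).
\]

This $Y$ is a nef intersection, of classes $A_i$ for $i\in S$ and then $u+A_i$ for $i\in I$. From $K_\bY=-Nu+2K_\bP$ we get:
\[
K_Y=-|S|\,u+2K_\bP+\sum_{i\in S}A_i+\sum_{i\in I}A_i.
\]
Take $b$ from Lemma \ref{kodaira} for $\mathcal H=u+3L$. For $1\le j\le|I|$, put $\mathcal M_j:=\kappa u-(j+1)L-K_Y$. Then:
\[
\mathcal M_j-b\mathcal H=(\kappa+|S|-b)\,u-\Big[(j+1+3b)L+2K_\bP+\sum_{i\in S}A_i+\sum_{i\in I}A_i\Big].
\]
There is a constant $\gamma=\gamma(\bP,L_\bullet)>0$ such that $\gamma\delta L$ minus the bracket is nef. So $\mathcal M_j-b\mathcal H$ is ample once $\kappa-b\ge100N\sigma\gamma\delta/\varepsilon$, and in particular for:
\[
\kappa\ge\kappa_1\rho,\qquad\kappa_1:=b+50N^2\gamma/\varepsilon.
\]
In the situation of (b) we can take $b=0$, $\varepsilon=1$ and $\gamma=N$, so that $\kappa_1=50N^3$.

For such $\kappa$, Lemma \ref{kodaira} gives:
\[
H^j\big(X_S,\ \Sym^\kappa\Omega_{X_I}|_{X_S}\otimes L^{-j-1}\big)=0\qquad{\scriptstyle(j\,\ge\,1)}.
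\]
By Castelnuovo--Mumford regularity \cite[Theorem 1.8.5]{Laz}, $\Sym^\kappa\Omega_{X_I}|_{X_S}\otimes L^{-1}$ is globally generated. Its restriction to $X$ surjects onto $\Sym^\kappa\Omega_V|_X\otimes L^{-1}$, which is therefore globally generated too. Tensoring with the very ample bundle $L$ proves the assertion. \qed

\section{\bf Absence of symmetric differentials of low degree}

In this section $\bP=\PP^N$ and $\deg H_i=d_i$. We only assume that all the $X_S$ are smooth of the expected dimensions.

\subsection{An effective Serre vanishing}

\begin{Lemma}\label{serre}
Let $M=X_J$, and let $\delta:=\max_{i\in J}d_i$, with $\delta:=0$ if $J=\emptyset$. Then for $k\ge0$:
\[
H^i\big(M,\Sym^k\Omega_M\otimes\cO(-a)\big)=0\qquad\text{for }i<\dim M\text{ and }a>kN\delta.
\]
\end{Lemma}

\begin{proof}
On $M$, the Jacobian matrix maps $\mathcal A:=\cO(1)^{N+1}$ onto $\mathcal N:=\bigoplus_{i\in J}\cO(d_i)$. The dual $\mathcal E_0$ of its kernel fits in the Euler sequence $0\to\Omega_M\to\mathcal E_0\to\cO\to0$. The Buchsbaum--Rim complex of a surjection of bundles is exact \cite[\S A2.6]{Eis}. Dualizing it gives exact sequences of bundles:
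\[
0\to\mathcal E_j\to\mathcal G_j\to\mathcal E_{j+1}\to0,\qquad
\mathcal G_j:={\textstyle\bigwedge^{|J|+1+j}}\mathcal A^\vee\otimes\Sym^j\mathcal N\otimes\det\mathcal N\qquad{\scriptstyle(j\,\ge\,0)}.
\]
Here $\mathcal G_j=0$ unless $|J|+j\le N$. So every $\mathcal G_j$ is a sum of line bundles $\cO(t)$ with $t\le N\delta$.

Let $\mathcal T$ be any tensor product of symmetric powers of the $\mathcal E_j$, of total degree $k$. It embeds into the corresponding product for the $\mathcal G_j$, which is a sum of line bundles $\cO(t)$ with $t\le kN\delta$. The quotient is filtered by bundles of the same kind as $\mathcal T$, again of total degree $k$. On the complete intersection $M$, we have $H^i(\cO(t))=0$ for $t<0$ and $i<\dim M$. By induction on $i$, for all $\mathcal T$ at once, it follows that $H^i(\mathcal T(-a))=0$ for $i<\dim M$ and $a>kN\delta$.

This applies to $\Sym^k\mathcal E_0$. The quotient $\Sym^k\mathcal E_0/\Sym^k\Omega_M$ is filtered by the $\Sym^j\Omega_M$ with $j<k$, so the lemma follows by induction on $k$.
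\end{proof}

\subsection{Proof of Theorem \ref{very} (c)}
For $J\subset S$, put $\mathcal F^k_{J,S}:=\Sym^k\Omega_{X_J}|_{X_S}$, and $\mathcal F^{-1}_{J,S}:=0$. A \emph{move} adds one index $l$ either to $S$ or to $J$. The two kinds of moves come with exact sequences:
\begin{equation}\label{moves}
\begin{aligned}
&0\to\mathcal F^k_{J,S}(-d_l)\to\mathcal F^k_{J,S}\to\mathcal F^k_{J,S\cup\{l\}}\to0&&{\scriptstyle(l\,\notin\,S)},\\
&0\to\mathcal F^{k-1}_{J,S}(-d_l)\to\mathcal F^k_{J,S}\to\mathcal F^k_{J\cup\{l\},S}\to0&&{\scriptstyle(l\,\in\,S\setminus J)}.
\end{aligned}
\end{equation}

Fix $1\le\kappa<\rho/N$, and introduce the hypersurfaces one at a time in order of increasing degree. Let $S$ be the set of indices already introduced, let $j$ be the next index, and put:
\[
S':=S\cup\{j\},\qquad J:=S\cap\{1,\dots,c\},\qquad J':=S'\cap\{1,\dots,c\}.
\]
At the start there are no sections, since $\Sym^\kappa\Omega_{\PP^N}$ embeds in a sum of copies of $\cO(-\kappa)$. So it suffices to prove that:
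\begin{equation}\label{onto}
H^0(\mathcal F^\kappa_{J,S})\to H^0(\mathcal F^\kappa_{J',S'})\quad\text{is surjective}.
\end{equation}

Let $J_0:=\{l\in J':\kappa Nd_l<d_j\}$, which is contained in $J$, and let $g:=|J'\setminus J_0|$. We claim that:
\begin{equation}\label{count}
|S'|+g\le N-1.
\end{equation}
Otherwise we could choose $I\subset J'\setminus J_0$ with $|I|=N-|S'|$. The pair $(I,S')$ would be admissible, and would give $\rho\le d_j/\min_Id_l\le\kappa N$, a contradiction.

Say that a pair of index sets has \emph{depth} $q$ if its bundles $\mathcal F^k$ satisfy $H^i(\mathcal F^k(-a))=0$ for all $i<q$, $0\le k\le\kappa$ and $a\ge d_j$. By Lemma \ref{serre}, the pair $(J_0,J_0)$ has depth $N-|J_0|$. By \eqref{moves}, a move turns a pair of depth $q$ into one of depth $q-1$. The path:
\[
(J_0,J_0)\ \rightsquigarrow\ (J_0,S)\ \rightsquigarrow\ (J,S)\ \rightsquigarrow\ (J,S')\ \rightsquigarrow\ (J',S')
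\]
consists of $|S'|-|J_0|+g$ moves. So every pair on it before the last move has depth at least $N-|S'|-g+1$, which is at least $2$ by \eqref{count}.

The one or two moves from $(J,S)$ to $(J',S')$ use the index $j$. For $k=\kappa$, the left-hand terms of their sequences \eqref{moves} therefore have vanishing $H^1$. This proves \eqref{onto}. \qed

\end{document}
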